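\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}

\subjclass[2020]{Primary 60F15, 60D05; Secondary 11K38, 62G07}
\keywords{convex sets, discrepancy, empirical processes, half-regions, log-concave densities}

\begin{document}

\title{Empirical Discrepancy for Convex Sets in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the largest difference, over all convex sets, between a law on $\R^3$ and the empirical measure of $n$ independent observations. Dimension three is critical for this quantity. Dudley's lower bound of 1982 and the entropy upper bound leave the power of $\log n$ in its order between $1/2$ and $1$. We show that the order is $n^{-1/2}(\log n)^{3/4}$, in mean and almost surely, for every bounded density with compact support and for every log-concave density. The lower bound holds for all laws that are not singular. As an application we improve the risk bound for the log-concave maximum likelihood estimator in dimension three, and show that it attains the minimax rate, with no logarithmic loss, in all higher dimensions.
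\end{abstract}

\maketitle

\section{Introduction and Some Notation}

The convex sets form one of the basic examples of empirical process theory. For uniform observations in the unit square they satisfy the central limit theorem \cite{bolt}, so the discrepancy has order $n^{-1/2}$. In dimension $d\ge4$ it has order $n^{-2/(d+1)}$; see \cite{schmidt,han,kdr}. Dimension three lies on the boundary between these cases. There Stute \cite{stute} proved the almost sure upper bound $n^{-1/2}(\log n)^{3/2}$, and chaining with Bronshtein's entropy estimate \cite{bron} gives $n^{-1/2}\log n$. Dudley \cite{dud82} proved a lower bound $n^{-1/2}(\log n)^{1/2}$, up to a power of $\log\log n$; see also the chapter on large classes in \cite{dudbook}. To our knowledge the exact order has remained open.

We show here that it is $n^{-1/2}(\log n)^{3/4}$. There are three parts to the paper. The upper bound, Theorem \ref{upper}, rests on an approximation property of concave functions given in Proposition \ref{approx}. The lower bound is Theorem \ref{lower}, and Theorem \ref{exact} and its corollaries combine the two. Finally, Theorem \ref{mle} applies the upper bound to density estimation. We first introduce some notation, and then describe the method and its relation to earlier work.

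Let $X_1,X_2,\dots$ be i.i.d.\ with law $P$ on $\R^d$, where $d\ge3$, and let $P_n$ be the empirical measure of the first $n$ of them. With $\mathcal K$ the class of convex Borel sets, put
\begin{equation}
\Delta_n=\sup_{K\in\mathcal K}|P_n(K)-P(K)|.
\end{equation}
For any finite signed measure, such a supremum is unchanged if we use only compact convex sets, by inner regularity. It is then also unchanged if we use only polytopes with rational vertices, by approximation from outside. Hence all our suprema are measurable. For $n\ge2$ we set
\begin{equation}
r_n=n^{-1/2}(\log n)^{3/4}\quad\text{if } d=3,\qquad r_n=n^{-2/(d+1)}\quad\text{if } d\ge4 .
\end{equation}
We write $|A|$ for Lebesgue measure, $\#A$ for cardinality, and $I=[0,1]$. The letters $c,C$ denote positive constants that depend only on $d$ and may change from line to line.

We phrase our brackets in terms of half-regions, following Kuelbs and Zinn \cite{kz}, who studied half-region depth. They observed that if an independent real random variable $Z$ with a regular density is added to a process, then the probability that the sum lies below a function $h$ becomes Lipschitz in $h$. The half-regions below $h-\delta$ and $h+\delta$ then form a small bracket. This gives $\sqrt n$ asymptotics over any class of functions whose sup-norm covering numbers satisfy
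\begin{equation}\label{kzcond}
\int_{0^+}(\log N(\epsilon))^{1/2}\epsilon^{-1/2}\,d\epsilon<\infty .
\end{equation}
For $h$ that is $1$-Lipschitz in a norm $\|\cdot\|$, the smoothed process $Z-\|t-U\|$ lies below $h$ exactly when $Z\le h(U)$. Thus the subgraph of $h$ is a half-region for the point $(U,Z)$, and their brackets become the classical ones for subgraphs \cite{dudbook}. A convex set in $\R^3$ is an intersection of six such half-regions, each bounded by a concave function of two variables. For these functions $\log N(\epsilon)$ has order $1/\epsilon$, so (\ref{kzcond}) just fails.

Two steps of our proof resemble their smoothing. In the upper bound, the density of the last coordinate makes the probability of a half-region Lipschitz in $h$ even for the $L_1$ norm. In that norm each concave function can be approximated, at most scales, much better than the entropy of the class suggests. In the lower bound we add an independent shift to the test sets. This lets very thin regions detect any absolutely continuous part of $P$.

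The exponent $3/4$ is familiar from the other standard borderline class, the lower layers in the plane. There it was found by Shor \cite{shor}, Leighton and Shor \cite{ls}, and Rhee and Talagrand \cite{rt}. Talagrand \cite{tal} explained it by the fact that curves of bounded length lie in an ellipsoid. The second derivatives of a concave function, however, are only measures, and need not be square integrable. The main new point below is that their sign supplies the required square summability across scales, provided each scale is measured in $L_{3/4}$. Our lower bound adapts the multiscale constructions of Dudley \cite{dud82} and Shor \cite{shor}.

\section{Convex Sets as Half-Regions and How They Can Be Approximated}

This section is deterministic. Subsection 2.1 reduces convex sets to concave functions, and subsection 2.2 approximates those functions when $d=3$.

\subsection{Half-Regions and Brackets}

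Let $\mathcal H$ be the class of concave $C^2$ functions $h$ on $I^{d-1}$ with $|h|\le d$ and $|\partial_ih|\le1$ for all $i$. There are $2d$ ways to choose a coordinate and a direction. For the $l$th choice, write $x\in I^d$ as $(u_l,y_l)$, where $y_l$ is $x_i$ or $1-x_i$, and $u_l$ lists the other coordinates. For a tuple $g=(g^1,\dots,g^{2d})$ of bounded Borel functions on $I^{d-1}$ define
\[
H(g)=\{x\in I^d: y_l\le g^l(u_l)\text{ for } l=1,\dots,2d\}.
\]
Integrating first in $y_l$, we obtain the Lipschitz property
\begin{equation}\label{lip}
|H(g)\,\triangle\, H(\tilde g)|\le\sum_{l=1}^{2d}\|g^l-\tilde g^l\|_1 .
\end{equation}

Bronshtein's theorem \cite{bron} states that a uniformly bounded, uniformly Lipschitz class of concave functions on $I^{k}$ has sup-norm entropy $O(\delta^{-k/2})$. Hence, for $0<\delta\le1$, there is a set $\mathcal N_\delta\subseteq\mathcal H$ that is $\delta$-dense in $\mathcal H$ for the sup-norm and satisfies
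\begin{equation}\label{entropy}
\log\#\mathcal N_\delta\le C\delta^{-(d-1)/2}.
\end{equation}

\begin{lem}\label{bracket}
If $K\subseteq I^d$ is nonempty, compact and convex, and $0<\delta\le1$, then there is $g\in\mathcal N_\delta^{2d}$ with $H(g-\delta)\subseteq K\subseteq H(g+\delta)$.
\end{lem}

\begin{proof}
For $u\in\R^{d-1}$ let
\[
h^l(u)=\min_{\xi\in[-1,1]^{d-1}}\Big(\langle\xi,u\rangle+\max_{x\in K}\big(y_l-\langle\xi,u_l\rangle\big)\Big).
\]
The set $K$ is the intersection of its supporting half-spaces, and each normal can be scaled so that its largest coordinate in absolute value is $\pm1$. Therefore $K=H(h)$. Each $h^l$ is concave and $1$-Lipschitz in each variable, and $1-d\le h^l\le1$ on $I^{d-1}$. By mollification it is a uniform limit of elements of $\mathcal H$. Since $\mathcal N_\delta$ is finite, $h^l$ is within $\delta$ of one of its elements.
\end{proof}

\subsection{Approximating Concave Functions of Two Variables}

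Here $d=3$. By (\ref{entropy}), a family of $\exp(C4^j)$ functions approximates all of $\mathcal H$ to within $4^{-j}$. The next result says that no single function needs an error of this size for many values of $j$.

\begin{prop}\label{approx}
There are finite sets $\mathcal A_j$, $j\ge0$, of bounded Borel functions on $I^2$, with $\log\#\mathcal A_j\le C4^j$, such that each $h\in\mathcal H$ has approximants $h_j\in\mathcal A_j$ satisfying
\begin{equation}\label{square}
\sum_{j\ge0}\big(4^j\|h-h_j\|_1\big)^2\le C .
\end{equation}
\end{prop}

The proof requires two lemmas. Let $\mathcal D_j$ be the set of dyadic squares of side $2^{-j}$ in $I^2$. If $w$ is a function on $I^2$ and $Q\in\mathcal D_j$, then $w_Q$ denotes $w$ transferred to $Q$ by dilation and translation, and set equal to zero elsewhere. Throughout this subsection $p=3/4$. The first lemma is a simple relative of Burkholder's square function inequality \cite{burk}.

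\begin{lem}\label{mart}
Let $\mu\ge0$ be a function on $I^2$ with finite integral $m$. Let $\mu_i$ be its conditional expectation given $\mathcal D_i$, and let $D_i=\mu_{i+1}-\mu_i$. Then $\sum_{i\ge0}\|D_i\|_p^2\le Cm^2$.
\end{lem}

\begin{proof}
Positivity gives $0\le\mu_{i+1}\le4\mu_i$. By Taylor's formula,
\[
x^p\le1+p(x-1)-c(x-1)^2,\qquad 0\le x\le4 .
\]
Take $x=\mu_{i+1}/\mu_i$, multiply by $\mu_i^p$ and integrate, omitting the squares on which $\mu_i=0$. The linear term has integral zero. So, with $v_i=\int D_i^2\mu_i^{p-2}$, we have $cv_i\le\int\mu_i^p-\int\mu_{i+1}^p$, and therefore $\sum_iv_i\le Cm^p$. H\"older's and Jensen's inequalities give
\[
\|D_i\|_p^2\le v_i\Big(\int\mu_i^p\Big)^{(2-p)/p}\le v_i\,m^{2-p}.
\]
Summing over $i$ completes the proof.
\end{proof}

We expand $h$ in Alpert's piecewise polynomial basis \cite{alpert}. Let $\phi_1,\phi_2,\phi_3$ be an orthonormal basis for the polynomials of degree at most two on $I$. Complete it by $\psi_1,\psi_2,\psi_3$ to an orthonormal basis for the functions that are such polynomials on each half of $I$. Denote the $27$ products $\psi_a\otimes\phi_b$, $\phi_a\otimes\psi_b$ and $\psi_a\otimes\psi_b$ by $w^e$. The nine functions $\phi_a\otimes\phi_b$, together with all the $w^e_Q$, form an orthogonal basis of $L_2(I^2)$. Hence
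\begin{equation}\label{expand}
h=q+\sum_{j\ge0}4^{-j}\sum_{Q\in\mathcal D_j}\sum_e c_{Q,e}\,w_Q^e,\qquad c_{Q,e}=16^j\int h\,w_Q^e ,
\end{equation}
where $q$ is in the span of the $\phi_a\otimes\phi_b$. Define $a_j\ge0$ by
\begin{equation}\label{aj}
a_j^p=4^{-j}\sum_{Q\in\mathcal D_j}\sum_e|c_{Q,e}|^p .
\end{equation}

\begin{lem}\label{coeff}
For every $h\in\mathcal H$ we have $\sum_{j\ge0}a_j^2\le C$.
\end{lem}

\begin{proof}
Consider $w^e=\psi\otimes\chi$, where $\psi$ is one of the $\psi_a$. The other products are treated by exchanging the variables. Let
\[
\Psi(t)=\int_0^t(t-s)\psi(s)\,ds .
\]
Since $\psi$ is orthogonal to $1$, $s$ and $s^2$, both $\Psi$ and $\Psi'$ vanish at $0$ and $1$, and $\int_0^1\Psi=0$. Put $\Theta=\Psi\otimes\chi$ and $\mu=-\partial_1^2h$. Then $\mu\ge0$, and $\int\mu\le2$ because $|\partial_1h|\le1$. Two integrations by parts give
\[
c_{Q,e}=-4^j\int_Q\mu\,\Theta_Q,\qquad Q\in\mathcal D_j .
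\]

Now write $\mu=\mu_j+\sum_{i\ge j}D_i$. The first term contributes nothing, as $\Theta$ has mean zero. The function $\Theta$ is bounded, and is Lipschitz on each quarter of $I^2$. So for $i>j$ the oscillation of $\Theta_Q$ on a square of $\mathcal D_i$ is at most $C2^{j-i}$, while $D_i$ has mean zero on that square. It follows that
\begin{equation}\label{cbound}
|c_{Q,e}|\le C\sum_{i\ge j}2^{j-i}\;4^j\!\int_Q|D_i| .
\end{equation}
The function $D_i$ is constant on each of $4^{i+1-j}$ equal parts of $Q$. By the subadditivity of $x\mapsto x^p$,
\[
\Big(4^j\int_Q|D_i|\Big)^p\le 4^{(i+1-j)(1-p)}\;4^j\!\int_Q|D_i|^p .
\]
Raise (\ref{cbound}) to the power $p=3/4$ and average over $Q$ to get
\[
4^{-j}\sum_{Q\in\mathcal D_j}|c_{Q,e}|^p\le C\sum_{i\ge j}2^{-(i-j)/4}\,\|D_i\|_p^p .
\]
By Lemma \ref{mart}, the sequence $(\|D_i\|_p^p)_i$ has bounded norm in $\ell_{2/p}$. Convolution with a summable sequence preserves this property, and the lemma follows on summing over $e$.
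\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
We round the coefficients in (\ref{expand}), as is usual for Besov balls \cite{bm}, but with a step that depends on $h$. Let $b_j$ be the least integer power of $2$ with
\[
b_j\ge2^{-j}+\sup_{i\ge0}2^{-|i-j|}a_i .
\]
Lemma \ref{coeff} gives $\sum_jb_j^2\le C$. In particular, as $h$ varies, $b_j$ takes at most $j+C$ values.

Fix $j$, and put $\tau_i=16^{i-j}b_j$. For $Q\in\mathcal D_i$, let $k_{Q,e}$ be the integer obtained by rounding $c_{Q,e}/\tau_i$ toward zero. We form $h_j$ by replacing each $c_{Q,e}$ with $\tau_ik_{Q,e}$, and by rounding the nine coefficients of $q$ to multiples of $8^{-j}$. Let $\mathcal A_j$ be the set of all functions that arise in this way.

First we estimate the error. Rounding $q$ costs at most $9\cdot8^{-j}\le9\cdot4^{-j}b_j$ in $L_1$. For $Q\in\mathcal D_i$ we have $\|w_Q^e\|_1\le4^{-i}$ and $|c_{Q,e}-\tau_ik_{Q,e}|\le\min(|c_{Q,e}|,\tau_i)$. So level $i$ costs at most
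\[
4^{-i}\min\big(27\tau_i,\ \tau_i^{1/4}a_i^{3/4}\big)\le
\begin{cases}
27\cdot4^{-j}b_j\,4^{i-j},& i\le j,\\
4^{-j}b_j\,2^{-(i-j)/4},& i>j .
\end{cases}
\]
Thus $\|h-h_j\|_1\le C4^{-j}b_j$, which proves (\ref{square}).

Next we count. By (\ref{aj}), the integers at level $i$ satisfy
\[
\sum_{Q\in\mathcal D_i}\sum_e|k_{Q,e}|^{p}\le4^i(a_i/\tau_i)^{p}\le L_i:=
\begin{cases}
4^i\,16^{j-i},& i\le j,\\
4^j\,2^{-(i-j)/4},& i>j .
\end{cases}
\]
In particular they vanish for large $i$. For every $s>0$, the number $N_i$ of integer arrays that obey this constraint satisfies
\[
\log N_i\le sL_i+27\cdot4^i\log\sum_{k\in\mathbb Z}e^{-s|k|^{p}} .
\]
The last sum is at most $1+Cs^{-4/3}$, and is at most $1+Ce^{-s}$ when $s\ge1$. For $i\le j$ take $s=16^{i-j}$, which gives $\log N_i\le C4^i(1+j-i)$. For $i>j$ take $s=2(i-j)$, which gives
\[
\log N_i\le C4^j\Big((i-j)2^{-(i-j)/4}+(4/e^2)^{i-j}\Big).
\]
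Hence $\sum_i\log N_i\le C4^j$. The choices of $b_j$ and of the rounded $q$ add at most $C(j+1)$ to $\log\#\mathcal A_j$, and the proposition is proved.
\end{proof}

\section{An Upper Bound for the Discrepancy}

We give the upper bound in a local form, which is what section 5 needs. The case $d\ge4$ is known \cite{han,kdr}. We include it because it follows from the same chain.

\begin{thm}\label{upper}
Let $B$ be a Borel subset of a translate of $I^d$, and suppose that $P(A\cap B)\le M|A|$ for all Borel sets $A$. With $\lambda=nM$,
\[
n\,\E\sup_{K\in\mathcal K}|(P_n-P)(K\cap B)|\le
\begin{cases}
C\lambda^{1/2}\big(\log(e+\lambda)\big)^{3/4},& d=3,\\
C\lambda^{(d-1)/(d+1)},& d\ge4 .
\end{cases}
\]
\end{thm}

\begin{proof}
We may assume $B\subseteq I^d$. If $\lambda\le1$, the left side is at most $2nP(B)\le2\lambda$, which is enough. So let $\lambda>1$, and write $\nu(A)=n(P_n-P)(A\cap B)$. Put
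\[
\theta=\frac{d-1}{d+1},\qquad \delta_j=4^{-2j/(d-1)} .
\]
Let $J$ be the least integer with $4^J\ge\lambda^\theta$, and let $\delta=\delta_J$. Then
\begin{equation}\label{scales}
\lambda\delta\le4^J\le4\lambda^\theta .
\end{equation}

If $d=3$, take $\mathcal A_j$ and $h_j$ from Proposition \ref{approx}. If $d\ge4$, take $\mathcal A_j=\mathcal N_{\delta_j}$, and let $h_j$ be an element within $\delta_j$ of $h$. Define the finite families
\[
\mathcal L_j=\{H(g):g\in\mathcal A_j^{2d}\}\quad(0\le j\le J),\qquad
\mathcal L_{J+1}=\{H(g\pm\delta):g\in\mathcal N_\delta^{2d}\},
\]
and let $\mathcal L_{-1}=\{\emptyset\}$. In all cases $\log\#\mathcal L_j\le C4^j$.

For subsets $A,A'$ of $I^d$, the variable $\nu(A)-\nu(A')$ is a sum of independent centered terms bounded by $2$, and its variance is at most $\lambda|A\triangle A'|$. Bernstein's inequality shows that for $t\ge1$
\[
\Pr\Big(|\nu(A)-\nu(A')|>t\big(2^j\sqrt{\lambda|A\triangle A'|}+4^j\big)\Big)\le2\exp(-t4^j/4).
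\]
Take a union bound over $j$ and over pairs of sets, and integrate in $t$. This produces a random variable $W\ge0$ with $\E W\le C$ such that
\begin{equation}\label{links}
|\nu(A)-\nu(A')|\le W\big(2^j\sqrt{\lambda|A\triangle A'|}+4^j\big)
\end{equation}
for all $0\le j\le J+1$, $A\in\mathcal L_j$ and $A'\in\mathcal L_{j-1}$.

Let $K\subseteq I^d$ be nonempty, compact and convex, and choose $g$ as in Lemma \ref{bracket}. By (\ref{lip}) the bracket has volume at most $4d\delta$, so
\begin{equation}\label{sandwich}
|\nu(K)|\le\max_\pm|\nu(H(g\pm\delta))|+4d\lambda\delta .
\end{equation}
Let $g_j$ be the tuple of approximants to $g$ at level $j$, and put $e_j=\sum_l\|g^l-g^l_j\|_1$. We apply (\ref{links}) along the chain
\[
\emptyset,\ H(g_0),\ H(g_1),\ \dots,\ H(g_J),\ H(g\pm\delta).
\]
The first symmetric difference has volume at most $1$. By (\ref{lip}), the intermediate ones have volume at most $e_{j-1}+e_j$, and the last has volume at most $e_J+2d\delta$. Using (\ref{scales}) and (\ref{sandwich}), we get
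\begin{equation}\label{chain}
|\nu(K)|\le C(1+W)\Big(\lambda^\theta+\sqrt\lambda\sum_{j=0}^J(4^je_j)^{1/2}\Big).
\end{equation}

When $d=3$, H\"older's inequality and (\ref{square}) give
\[
\sum_{j=0}^J(4^je_j)^{1/2}\le(J+1)^{3/4}\Big(\sum_{j}(4^je_j)^2\Big)^{1/4}\le C\big(\log(e+\lambda)\big)^{3/4}.
\]
When $d\ge4$ we have $e_j\le2d\delta_j$, and $4^j\delta_j$ grows geometrically. So the second term in the last factor of (\ref{chain}) is at most $C2^J\sqrt{\lambda\delta}\le C\lambda^\theta$. These bounds do not depend on $K$, and taking expectations proves the theorem.
\end{proof}

\section{A Matching Lower Bound}

In this section $d=3$. Any law that is not singular satisfies the hypothesis of the next theorem for some $\rho$ and some $G$ of positive volume.

\begin{thm}\label{lower}
Let $\rho>0$, and let $G$ be a Borel subset of a translate of $I^3$. Suppose that $P(A)\ge\rho|A\cap G|$ for all Borel sets $A$. Then, for all $n\ge n_0(\rho)$,
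\begin{equation}
\E\Delta_n\ge c\sqrt\rho\,|G|\,n^{-1/2}(\log n)^{3/4}-n^{-1/2}.
\end{equation}
\end{thm}

We construct a finite family of convex sets indexed by signs, and then let the data choose the signs. Fix a smooth function $\varphi:\R^2\to[0,1]$ that is supported in the open unit square and equals $1$ on $[1/4,3/4]^2$. Let $\kappa\ge1$ bound the Euclidean norms of $\nabla^2\varphi$ and $\nabla^3\varphi$. For an integer $J\ge1$ put
\[
\eta=\frac1{8\kappa\sqrt J}.
\]

Given signs $\varepsilon_Q=\pm1$ for $Q\in\mathcal D_j$, $0\le j<J$, we define functions on $I^2$ as follows. Start with $g_0(u)=-\|u\|^2/2$. Once $g_j$ is known, put $F_j=\nabla^2(g_j-g_0)$. Call $Q\in\mathcal D_j$ \emph{active} if $\|F_j\|\le1/2$ throughout $Q$, where $\|\cdot\|$ is the Frobenius norm, and set
\[
g_{j+1}=g_j+\eta4^{-j}\sum_{Q\in\mathcal D_j\text{ active}}\varepsilon_Q\varphi_Q .
\]
Let $Q^\circ$ be the square concentric with $Q$ and of half its side. For active $Q\in\mathcal D_j$ define
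\[
R_Q(\varepsilon)=\{(u,y):u\in Q^\circ,\ |y-g_j(u)|<\eta4^{-j}/2\},
\]
a set of volume $\eta16^{-j}/4$. For inactive $Q$ let $R_Q(\varepsilon)=\emptyset$. Note that $R_Q(\varepsilon)$ depends only on the signs at levels before that of $Q$. Finally, let
\[
K_\varepsilon=\{(u,y):u\in I^2,\ -2\le y\le g_J(u)\}.
\]
Since $|g_j-g_0|\le4\eta/3\le1/6$, all these sets lie in $[-2,2]^3$.

\begin{lem}\label{tree}
(i) Each $K_\varepsilon$ is convex.

(ii) For fixed $\varepsilon$ the sets $R_Q(\varepsilon)$ are disjoint. The set $K_\varepsilon$ contains $R_Q(\varepsilon)$ if $\varepsilon_Q=1$, and is disjoint from it if $\varepsilon_Q=-1$.

(iii) If the signs are independent and symmetric, then each square is active with probability at least $3/4$.
\end{lem}

\begin{proof}
The difference $F_{j+1}-F_j$ vanishes on inactive squares, and has norm at most $\eta\kappa\le1/8$ on active ones. By induction $\|F_j\|\le1$ everywhere. As $\nabla^2g_0$ is minus the identity, $g_J$ is concave. This proves (i).

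Let $Q\in\mathcal D_j$ be active and let $u\in Q^\circ$. Then $g_{j+1}(u)=g_j(u)+\varepsilon_Q\eta4^{-j}$. For $j<i\le J$,
\[
|g_i(u)-g_{j+1}(u)|+\eta4^{-i}/2\le\eta\sum_{l>j}4^{-l}=\eta4^{-j}/3 .
\]
Hence $\varepsilon_Q(y-g_j(u))\ge2\eta4^{-j}/3$ whenever $(u,y)$ lies on the graph of $g_J$ or in a set $R_{Q'}(\varepsilon)$ of a later level. Sets of the same level lie over disjoint squares. This proves (ii).

For (iii), let $u$ be the center of $Q\in\mathcal D_j$. The sequence $F_i(u)$ is a martingale with increments of norm at most $\eta\kappa$, so $\E\|F_j(u)\|^2\le J\eta^2\kappa^2=1/64$. Thus $\|F_j(u)\|\le1/4$ with probability at least $3/4$. The Lipschitz constant of $F_j$ is at most $\eta\kappa\sum_{i<j}2^i\le2^j/8$. On this event, therefore, $\|F_j\|\le3/8$ throughout $Q$.
\end{proof}

\begin{lem}\label{poisson}
Let $N$ be Poisson with mean $t\ge0$, and let $U$ be independent of $N$ and uniform on $(0,1)$. Put $s=1$ if $N+U$ exceeds its smallest median, and $s=-1$ otherwise. Then $s$ is symmetric, and
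\[
\gamma(t):=\E(N-t\mid s=1)\ge\frac{t}{\sqrt{1+6t}} .
\]
\end{lem}

\begin{proof}
The law of $N+U$ is continuous, so $s$ is symmetric. Let $m$ be the integer part of the median, and let $N'$ be an independent copy of $N$. Then
\[
\gamma(t)=\E\,s(N-t)=\E\,s(N-m)=\E|N-m|\ge\tfrac12\E|N-N'| .
\]
The variable $V=N-N'$ has $\E V^2=2t$ and $\E V^4=2t+12t^2$. For $t>0$, H\"older's inequality gives $\E|V|\ge(\E V^2)^{3/2}(\E V^4)^{-1/2}=2t/\sqrt{1+6t}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
We may assume $G\subseteq I^3$. Take $J=\lfloor(\log n)/4\rfloor$, so that $16^J\le n^{0.7}$. For $n\ge n_0(\rho)$ we then have $J\ge1$ and
\[
T_j:=n\rho\,\eta16^{-j}/4\ge1,\qquad 0\le j<J .
\]
Let $N$ be Poisson with mean $n$ and independent of the $X_i$. Then $\Pi=\sum_{i\le N}\delta_{X_i}$ is a Poisson process with intensity $nP$. Since $|\Pi(K)-nP_n(K)|\le|N-n|$ for every $K$,
\begin{equation}\label{depois}
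n\,\E\Delta_n\ge\Gamma-\sqrt n,\qquad \Gamma:=\E\sup_{K\in\mathcal K}\big(\Pi(K)-nP(K)\big).
\end{equation}

Fix $z\in\R^3$, and take independent uniform variables $U_Q$, one for each square, independent of $\Pi$. Let $s_Q(\varepsilon)$ be the sign that Lemma \ref{poisson} assigns to the count $\Pi(R_Q(\varepsilon)+z)$ and the variable $U_Q$. Consider the events
\[
\Omega_\varepsilon=\{s_Q(\varepsilon)=\varepsilon_Q\text{ for all }Q\}.
\]
These equations determine $\varepsilon$ level by level, so the $\Omega_\varepsilon$ partition the probability space. For fixed $\varepsilon$, Lemma \ref{tree}(ii) shows that the $s_Q(\varepsilon)$ are independent symmetric signs. Hence all the $\Omega_\varepsilon$ have the same probability.

Moreover, $\Omega_\varepsilon$ is independent of the restriction of $\Pi$ to the complement of the sets $R_Q(\varepsilon)+z$. Using Lemma \ref{tree}(ii) again, we find
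\[
\E\big((\Pi-nP)(K_\varepsilon+z)\mid\Omega_\varepsilon\big)=\sum_{Q:\,\varepsilon_Q=1}\gamma\big(nP(R_Q(\varepsilon)+z)\big).
\]
By Lemma \ref{tree}(i), $\Gamma$ is at least the average of the right side over all $\varepsilon$. In this average $\varepsilon_Q$ is independent of $R_Q(\varepsilon)$. Thus, for every $z$,
\begin{equation}\label{fixedz}
\Gamma\ge\frac12\sum_{j<J}\sum_{Q\in\mathcal D_j}\E_\varepsilon\,\gamma\big(nP(R_Q(\varepsilon)+z)\big).
\end{equation}

We now smooth, replacing $z$ by a random vector $Z$ that is uniform on $[-2,3]^3$. For any Borel set $R\subseteq[-2,2]^3$, Fubini's theorem gives
\[
\E_Z|(R+Z)\cap G|=|R|\,|G|/125 .
\]
Let $Q\in\mathcal D_j$ be active, and put $t=n\rho|(R_Q(\varepsilon)+Z)\cap G|$. Then $t\le T_j$ and $t\le nP(R_Q(\varepsilon)+Z)$. The lower bound in Lemma \ref{poisson} is increasing, so
\[
\E_Z\,\gamma\big(nP(R_Q(\varepsilon)+Z)\big)\ge\frac{\E_Z\,t}{\sqrt{7T_j}}=\frac{|G|}{125}\sqrt{T_j/7}.
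\]
Substitute this in (\ref{fixedz}) and apply Lemma \ref{tree}(iii). We obtain
\[
\Gamma\ge c|G|\sum_{j<J}4^j\sqrt{T_j}\ge c|G|\,J\sqrt{n\rho\eta}\ge c|G|\sqrt{n\rho}\;J^{3/4}.
\]
Together with (\ref{depois}), this proves the theorem.
\end{proof}

\subsection{The Exact Order for Smoothed and Log-Concave Laws}

For a density $f$ and $v\in\mathbb Z^d$, let $M_v(f)$ be the essential supremum of $f$ on $v+[0,1)^d$, and put
\[
\sigma(f)=\sum_{v\in\mathbb Z^d}M_v(f)^{1/2}.
\]
This sum is finite, for example, when $f$ is bounded and has compact support. Conditions of this type for unbounded domains appear in \cite{vdv}.

\begin{thm}\label{exact}
Suppose that $P$ has a density $f$ on $\R^3$ with $\sigma(f)<\infty$. Then
\[
0<\liminf_{n\to\infty}\frac{\sqrt n\,\E\Delta_n}{(\log n)^{3/4}}\le\limsup_{n\to\infty}\frac{\sqrt n\,\E\Delta_n}{(\log n)^{3/4}}\le C\sigma(f),
\]
and $\Delta_n/\E\Delta_n\to1$ with probability one.
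\end{thm}

\begin{proof}
Applying Theorem \ref{upper} to each cube $v+[0,1)^3$ and summing gives
\begin{equation}\label{global}
\E\Delta_n\le C\sigma(f)\,n^{-1/2}\big(\log(e+n\|f\|_\infty)\big)^{3/4}.
\end{equation}
The lower bound follows from Theorem \ref{lower}. Changing one observation changes $\Delta_n$ by at most $1/n$, so the bounded differences inequality \cite{mcd} gives
\[
\Pr\big(\sqrt n\,|\Delta_n-\E\Delta_n|>t\big)\le2e^{-2t^2}.
\]
Take $t=(\log n)^{2/3}$ and apply the Borel--Cantelli lemma.
\end{proof}

Some regularity of $P$ is needed for the upper bound. If $P$ is uniform on a sphere, then the convex hull of the sample has $P$-measure zero, and $\Delta_n=1$. As with half-region depth in \cite{kz}, smoothing the data removes the degeneracy.

\begin{cor}
Let $P$ be the law of $Y+Z$, where $Y$ is any bounded random vector in $\R^3$, and $Z$ is independent of $Y$ with a density $f_Z$ such that $\sigma(f_Z)<\infty$. Then $\Delta_n$ has exact order $n^{-1/2}(\log n)^{3/4}$, in mean and with probability one.
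\end{cor}

\begin{proof}
The density of $P$ is $f(x)=\E f_Z(x-Y)$. So $M_v(f)$ is at most the maximum of $M_w(f_Z)$ over those $w$ within a fixed distance of $v$. Hence $\sigma(f)<\infty$.
\end{proof}

We take log-concave densities to be upper semicontinuous. It is known \cite{lv,ks} that there are constants $A,\alpha>0$, depending only on $d$, such that every log-concave density $f$ on $\R^d$ with mean zero and identity covariance satisfies
\begin{equation}\label{envelope}
f(x)\le Ae^{-\alpha\|x\|}\ \text{ for all }x,\qquad f(x)\ge\alpha\ \text{ for }\|x\|\le\alpha .
\end{equation}

\begin{cor}
There are absolute constants $c,C$ such that, for every log-concave density on $\R^3$ and every $n\ge2$,
\[
c\,n^{-1/2}(\log n)^{3/4}\le\E\Delta_n\le C\,n^{-1/2}(\log n)^{3/4}.
\]
In particular this holds for the uniform law on any convex body.
\end{cor}

\begin{proof}
Since $\Delta_n$ is invariant under affine maps, we may assume (\ref{envelope}). The upper bound is then (\ref{global}). The lower bound follows from Theorem \ref{lower} when $n$ exceeds an absolute constant, and from $\Delta_n\ge1/n$ otherwise.
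\end{proof}

\section{Maximum Likelihood for Log-Concave Densities}

Let $P$ have a log-concave density $f_0$ on $\R^d$. For $n\ge d+1$ there is, with probability one, a unique log-concave density $\hat f$ that maximizes the likelihood, and it is affine equivariant \cite{css,ks}. Write $d_H^2(f,g)=\int(\sqrt f-\sqrt g)^2$.

Kim and Samworth \cite{ks} proved that for $d\ge2$ the worst-case risk of any estimator in this loss is at least $cn^{-2/(d+1)}$. For $d=3$ they bounded the risk of $\hat f$ by $Cn^{-1/2}\log n$. For $d\ge4$, Kur, Dagan and Rakhlin \cite{kdr} and Han \cite{han} showed that $\hat f$ attains the minimax rate up to logarithmic factors. The reduction of this problem to the discrepancy of convex level sets comes from \cite{cdss,kdr}. We give a form of that reduction which loses no logarithm.

\begin{thm}\label{mle}
For $d\ge3$, $n\ge d+1$ and every log-concave density $f_0$ on $\R^d$,
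\[
\E\,d_H^2(\hat f,f_0)\le Cr_n .
\]
Thus the risk is at most $Cn^{-1/2}(\log n)^{3/4}$ when $d=3$, and $\hat f$ attains the minimax rate $n^{-2/(d+1)}$ when $d\ge4$.
\end{thm}

\begin{proof}
By equivariance we may assume that $f_0$ satisfies (\ref{envelope}). For $t>0$ let
\[
\Delta_n(t)=\sup_{K\in\mathcal K}\big|(P_n-P)(K\cap\{f_0\le t\})\big|,
\]
so that $\Delta_n=\Delta_n(A)$. Apply Theorem \ref{upper} to the part of $\{f_0\le t\}$ in each cube $v+[0,1)^d$, with $M=\min(t,M_v(f_0))$. Since $M\le A$ and $(d-1)/(d+1)\ge1/2$, this gives
\begin{equation}\label{levels}
\E\Delta_n(t)\le Cr_n\sum_v\min(t,M_v(f_0))^{1/2}\le Cr_n\min(t^{1/4},1).
\end{equation}
In the last step we used $\min(t,x)^{1/2}\le t^{1/4}x^{1/4}$ and (\ref{envelope}).

Next we bound $\hat M=\max\hat f$. By (\ref{envelope}), $\int f_0\log^2f_0\le C$. So Chebyshev's inequality, Markov's inequality and (\ref{levels}) give a constant $C_1$, depending only on $d$, for which the event
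\[
\Omega_0=\Big\{\Delta_n\le1/4,\ \int\log f_0\,dP_n\ge-C_1\Big\}
\]
has probability at least $1-Cr_n$. Consider the convex sets $L_k=\{\hat f\ge\hat Me^{-k}\}$. We have $|L_1|\le e/\hat M$. For $k\ge1$, log-concavity shows that $L_k$ lies in the dilate of $L_1$ by the factor $k$ about a mode. Hence $|L_k|\le ek^d/\hat M$.

Take $k=(\hat M/(4eA))^{1/d}$. If $k\ge1$, then $P(L_k)\le1/4$. On $\Omega_0$ it follows that $P_n(L_k)\le1/2$, and therefore
\[
-C_1\le\int\log f_0\,dP_n\le\int\log\hat f\,dP_n\le\log\hat M-k/2 .
\]
Whether or not $k\ge1$, we conclude that $\hat M\le C_2$ on $\Omega_0$, where $C_2$ depends only on $d$.

Now put $\bar f=(\hat f+f_0)/2$, as in \cite[Chapter 4]{vdg}. Concavity of the logarithm and the definition of $\hat f$ give $\int\log(\bar f/f_0)\,dP_n\ge0$. We also have the elementary inequalities
\[
d_H^2(\hat f,f_0)\le16\,d_H^2(\bar f,f_0)\le-16\int\log(\bar f/f_0)\,dP .
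\]
Consequently,
\begin{equation}\label{basic}
d_H^2(\hat f,f_0)\le16\int\log(1+\hat f/f_0)\,d(P_n-P).
\end{equation}
At every point where $f_0>0$,
\[
\log(1+\hat f/f_0)=\int_0^{\hat M}\!\!\int_0^\infty\mathbf 1\{\hat f>s\}\,\mathbf 1\{f_0\le t\}\,\frac{dt\,ds}{(s+t)^2}.
\]
The sets $\{\hat f>s\}$ are convex. So on $\Omega_0$, Fubini's theorem and (\ref{basic}) yield
\[
d_H^2(\hat f,f_0)\le16\int_0^\infty\Delta_n(t)\,\frac{C_2\,dt}{t(t+C_2)} .
\]
By (\ref{levels}) the right side has expectation at most $Cr_n$. Since $d_H^2\le2$, the complement of $\Omega_0$ also contributes at most $Cr_n$.
\end{proof}

\begin{rem}
Theorem \ref{lower} shows that for $d=3$ the bound (\ref{levels}) cannot be improved in its dependence on $n$. It gives no lower bound for the risk of $\hat f$, since the integral over $s$ may involve cancellation. We do not decide whether that risk has order $n^{-1/2}$, or whether the ratio in Theorem \ref{exact} has a limit.
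\end{rem}

\begin{thebibliography}{99}

\bibitem{alpert} B.~K. Alpert, A class of bases in $L^2$ for the sparse representation of integral operators, \emph{SIAM J. Math. Anal.} 24 (1993), 246--262.

\bibitem{bm} L. Birg\'e and P. Massart, An adaptive compression algorithm in Besov spaces, \emph{Constr. Approx.} 16 (2000), 1--36.

\bibitem{bolt} E. Bolthausen, Weak convergence of an empirical process indexed by the closed convex subsets of $I^2$, \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978), 173--181.

\bibitem{bron} E.~M. Bronshtein, $\varepsilon$-entropy of convex sets and functions, \emph{Siberian Math. J.} 17 (1976), 393--398.

\bibitem{burk} D.~L. Burkholder, Martingale transforms, \emph{Ann. Math. Statist.} 37 (1966), 1494--1504.

\bibitem{cdss} T. Carpenter, I. Diakonikolas, A. Sidiropoulos and A. Stewart, Near-optimal sample complexity bounds for maximum likelihood estimation of multivariate log-concave densities, \emph{Proc. 31st Conference on Learning Theory}, 2018.

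\bibitem{css} M. Cule, R. Samworth and M. Stewart, Maximum likelihood estimation of a multi-dimensional log-concave density, \emph{J. R. Stat. Soc. Ser. B} 72 (2010), 545--607.

\bibitem{dud82} R.~M. Dudley, Empirical and Poisson processes on classes of sets or functions too large for central limit theorems, \emph{Z. Wahrsch. Verw. Gebiete} 61 (1982), 355--368.

\bibitem{dudbook} R.~M. Dudley, \emph{Uniform Central Limit Theorems}, 2nd ed., Cambridge University Press, 2014.

\bibitem{han} Q. Han, Set structured global empirical risk minimizers are rate optimal in general dimensions, \emph{Ann. Statist.} 49 (2021), 2642--2671.

\bibitem{ks} A.~K.~H. Kim and R.~J. Samworth, Global rates of convergence in log-concave density estimation, \emph{Ann. Statist.} 44 (2016), 2756--2779.

\bibitem{kz} J. Kuelbs and J. Zinn, Half-region depth for stochastic processes, \emph{J. Multivariate Anal.} 142 (2015), 86--105.

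\bibitem{kdr} G. Kur, Y. Dagan and A. Rakhlin, Optimality of maximum likelihood for log-concave density estimation and bounded convex regression, arXiv:1903.05315.

\bibitem{ls} T. Leighton and P. Shor, Tight bounds for minimax grid matching with applications to the average case analysis of algorithms, \emph{Combinatorica} 9 (1989), 161--187.

\bibitem{lv} L. Lov\'asz and S. Vempala, The geometry of logconcave functions and sampling algorithms, \emph{Random Structures Algorithms} 30 (2007), 307--358.

\bibitem{mcd} C. McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics, 1989}, Cambridge University Press, 148--188.

\bibitem{rt} W.~T. Rhee and M. Talagrand, Exact bounds for the stochastic upward matching problem, \emph{Trans. Amer. Math. Soc.} 307 (1988), 109--125.

\bibitem{schmidt} W.~M. Schmidt, Irregularities of distribution IX, \emph{Acta Arith.} 27 (1975), 385--396.

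\bibitem{shor} P.~W. Shor, The average-case analysis of some on-line algorithms for bin packing, \emph{Combinatorica} 6 (1986), 179--200.

\bibitem{stute} W. Stute, Convergence rates for the isotrope discrepancy, \emph{Ann. Probab.} 5 (1977), 707--723.

\bibitem{tal} M. Talagrand, Matching theorems and empirical discrepancy computations using majorizing measures, \emph{J. Amer. Math. Soc.} 7 (1994), 455--537.

\bibitem{vdg} S. van de Geer, \emph{Empirical Processes in M-Estimation}, Cambridge University Press, 2000.

\bibitem{vdv} A.~W. van der Vaart, New Donsker classes, \emph{Ann. Probab.} 24 (1996), 2128--2140.

\end{thebibliography}

\end{document}
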